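\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\e{\varepsilon}
\def\vs{\varsigma}
\def\L{\Lambda}
\def\GG{\mathcal G}
\def\MM{\mathcal M}
\def\PP{\mathcal P}
\def\QQ{\mathcal Q}
\def\Cox{\hfill$\Box$}

\begin{document}
\title{A class of planar particle systems with short-range pair potential and algebraic positional order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A two-dimensional solid is expected to show power-law singularities in place of Bragg peaks. We construct translation-invariant pair potentials for identical point particles in the plane for which this can be proved at positive temperature. They have a hard core, decay faster than any prescribed function, and are not radial. Given $\eta>0$, the potential and the activity can be chosen so that the structure factor of a translation-invariant Gibbs measure, in a square of side $\ell$ and at prescribed wave vectors, lies between $c\ell^{2-\eta}$ and $C\ell^{2-\eta'}$ with $\eta'>0$. In three and more dimensions the construction yields quasicrystals.
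\end{abstract}

\section{Introduction}

What distinguishes a solid from a fluid in two dimensions? Peierls and Landau observed that thermal fluctuations destroy the periodicity of a planar crystal. Jancovici \cite{Ja} found that in the harmonic approximation positional correlations nevertheless decay only like a small power of the distance. The theory of two-dimensional melting \cite{KT,NH} asserts that this algebraic order persists in genuine particle systems, where vacancies and dislocations are present, and takes it as the signature of the solid phase. Simulations support this picture \cite{BK}.

The rigorous results on positional order concern its absence. Mermin \cite{Me} excluded Bragg peaks. Fr\"ohlich and Pfister \cite{FP} and Richthammer \cite{Ri} proved translation invariance of the Gibbs measures for large classes of potentials. Power-law lower bounds are known for rotators on a lattice \cite{FS} and on quenched random graphs \cite{DG}. Orientational order is known in models whose particles are labelled by a reference lattice \cite{HMR}. For unlabelled particles, phase transitions have been proved with several species \cite{Ru}, with many-body forces \cite{LMP,DR}, with a pair interaction tied to a fixed grid \cite{HJLP}, and recently for a radial potential with a slowly decaying tail \cite{OA}. These results do not address positional order; see \cite{BL} for a survey of the crystallization problem. To our knowledge, algebraic positional order has not been established for any system of identical particles with a translation-invariant short-range pair potential.

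\medskip
In this paper we construct such systems. We start from an idea of Jahnel and K\"ulske \cite{JK}, which builds on \cite{EKO}. When a rotator model is projected finely enough onto a smaller state space, the forgotten variables are only weakly coupled. The image is therefore again a short-range system, and it retains the rotation symmetry in hidden form. In \cite{JK} the hidden rotation becomes the time step of a probabilistic cellular automaton. Here it becomes a translation in space.

\subsection{Continuum particle systems -- Main result}

A \emph{pair potential} is an even function $V:\R^d\to(-\infty,\infty]$, into which we absorb the inverse temperature. Let $\psi:[0,\infty)\to(0,\infty)$ be decreasing, with $\psi(t)\le e^{-t}$. We call $V$ \emph{$\psi$-short-ranged} if $e^{-V}$ is continuous and vanishes near the origin, and $|V(x)|\le\psi(|x|)$ for all large $|x|$.

A point process $X$ is a \emph{Gibbs measure} for $V$ at activity $z$ if
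\begin{equation}\label{GNZ}
\E\sum_{x\in X}h(x,X\setminus x)=z\int dx\,\E\Big[h(x,X)\prod_{y\in X}e^{-V(y-x)}\Big]
\end{equation}
for all $h\ge0$. This is equivalent to the DLR equations \cite{NZ}. With $\L_\ell=[0,\ell)^d$, the \emph{structure factor} is
\[
S_\ell(k)=\ell^{-d}\,\E\Big|\sum_{x\in X\cap\L_\ell}e^{ik\cdot x}\Big|^2 .
\]
For $d=2$ and $k\neq0$ it is bounded in a fluid with integrable correlations, and it is of order $\ell^2$ at a Bragg peak.

\begin{thm}\label{main}
Let $d=2$ and $0<\eta<1$, let $\psi$ be as above, and let $k_1,\dots,k_m\in\R^2$ be linearly independent over $\mathbb Q$. There exist a $\psi$-short-ranged pair potential, an activity $z>0$, a translation-invariant Gibbs measure for them, and constants $c,C,\eta'>0$ such that
\[
c\,\ell^{2-\eta}\le S_\ell(k_l)\le C\,\ell^{2-\eta'}
\]
for $l=1,\dots,m$ and all large $\ell$.
\end{thm}

For a planar solid take $k_1,k_2$ to be a basis of the reciprocal lattice. The lower bound implies that the truncated pair correlation function is not $O(|x|^{-a})$ for any $a>\eta$.

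This is an existence theorem, and the potentials are artificial. They are not radial, not of finite range, and not claimed to be smooth. The set $\{V=\infty\}$ is a ball with finitely many small holes. The wavelengths are much smaller than the distance between particles, so most sites of the lattice are vacant. The conclusion is proved at one temperature and one activity, and we make no statement about melting.

\subsection{Comparison with higher dimensions}

For $d\ge3$ the rotators order, and the power laws turn into Bragg peaks. Since $m$ is arbitrary, the peaks need not lie on a lattice.

\begin{thm}\label{quasi}
Let $m>d\ge3$, let $\psi$ be as above, and let $k_1,\dots,k_m\in\R^d$ be linearly independent over $\mathbb Q$. There exist a $\psi$-short-ranged pair potential, an activity, an ergodic Gibbs measure for them, and $c>0$ such that $S_\ell(k_l)\ge c\,\ell^d$ for all $l$ and all large $\ell$.
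\end{thm}

One may take unit vectors along the six fivefold axes of the icosahedron. For lattice systems, non-periodic order at positive temperature was obtained in \cite{EMZ,MT}.

\subsection{Ideas of the proof}

A. The first layer is a gas of particles carrying ferromagnetic rotators. It has algebraic order by \cite{FS,DG}, see Section \ref{first}.

B. We move each particle to a nearby point $y$ at which the rapidly varying phases $Kk_l\cdot y$ reproduce its angles, and forget the angles. Up to a weak interaction through the forgotten variables, the image is a gas with an oscillating pair potential.

C. We reproduce this weak interaction \emph{exactly} by new, very weakly coupled rotators. This is the main work. The interaction is first concentrated on rare groups of particles. Each group is replaced by a rigid cluster of six particles, whose internal angle differences encode the group. The hard core excludes all unwanted terms. Steps B and C occupy Section \ref{proofs}.

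D. We repeat B and C infinitely often. In the limit only a pair potential is left. A covariance inequality for the first layer carries the power law through all steps, see Section \ref{limit}.

\medskip
Simulating one interaction by gadgets built from another is familiar for lattice spins \cite{DC}. Correcting errors by ever faster oscillations goes back to Nash's work on isometric embeddings.

\section{Rotator gases and the transfer map}

\subsection{Geometry and notation}

Let $B(x,a)$ denote an open ball. Put $w_k=100^ke_1$ for $1\le k\le6$ and $r=100^8$, and define
\[
O_h=\{|x|>r+h\}\cup\bigcup_{j\ne k}B(w_k-w_j,1-h),\qquad 0\le h<\tfrac12 .
\]
A set $X\subset\R^d$ is \emph{admissible} if all its non-zero differences lie in $O_0$. Its points are then at least $9000$ apart.

\begin{lem}\label{geo}
Let $X$ be admissible.
\begin{enumerate}
\item Suppose that two particles differ by $\sum_kn_kw_k$ up to an error of at most $20$, with integers $|n_k|\le9$. Then either all $n_k$ vanish and the particles coincide, or the sum has the form $w_k-w_j$.
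\item Being at distance at most $r$ is an equivalence relation on $X$. Each class, called a \emph{cluster}, can be written as $\{C_k\}_{k\in I}$ with $I\subset\{1,\dots,6\}$ and $C_k-C_j\in B(\vs_C(w_k-w_j),1)$ for a sign $\vs_C$. If $|I|\ge3$, the sign and the numbering are unique.
\end{enumerate}
\end{lem}

\textbf{Proof: }A non-trivial integer combination of the $w_k$ with coefficients of modulus at most $10$ has length at least $100$. A non-zero difference of length at most $r$ lies in one of the small balls. This gives part 1 and transitivity.

Fix a particle of a cluster, and assign to every other particle the pair $(k,j)$ of the ball containing their difference. By part 1 any two of these pairs share the first or the second index. Hence they all share the second index ($\vs=+$) or all share the first ($\vs=-$). For two or more pairs these cases exclude each other. \Cox

\medskip
A cluster of six particles is called an \emph{anchor}.

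Let $G=(\R/2\pi\Z)^{\mathbb N}$, with Haar measure $d\theta$ and characters $e^{ip\cdot\theta}$. A sequence $(c_n)$ is \emph{rapid} if $\sum|c_n|^a<\infty$ for all $a>0$. A function on $\R^d\times G$ is \emph{regular} if, for $x$ in any given ball, it equals a series $\sum_nc_ne^{i(\xi_n\cdot x+p_n\cdot\theta)}$ with rapid coefficients. The frequencies $\xi_n\in\R^d$ are unrestricted.

A \emph{rotator gas of range $R\ge r+1$} is a pair $(z,F)$ with $z>0$ and $F(x,\theta)=\chi(x)H(x,\theta)$, where
\begin{itemize}
\item $\chi:\R^d\to[0,1]$ is smooth and even, and $\{\chi>0\}=O_h$ for some $h<\frac12$;
\item $H>0$ is regular and $H(-x,-\theta)=H(x,\theta)$;
\item $\chi=H=1$ for $|x|\ge R$.
\end{itemize}
It defines a $\sigma$-finite measure on finite marked configurations,
\[
\GG_{z,F}=\sum_{N\ge0}\frac{z^N}{N!}\prod_{i<j}F(x_j-x_i,\theta_j-\theta_i)\prod_{i=1}^Ndx_i\,d\theta_i .
\]
Its Gibbs measures are defined as in \eqref{GNZ}. We call one \emph{invariant} if it is preserved by translations and by adding a constant to all marks.

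The weight for inserting a particle into an admissible configuration is bounded. Consequently the $n$-th correlation function is at most $C^n$, and a region $D$ is empty with probability at least $e^{-C|D|}$. We write $\Delta_u=u+[0,1)^d$.

\subsection{The first-layer model}\label{first}

Let $R_0=9dr$. Take $\chi_0$ as above with $h=0$ and $\chi_0=1$ for $|x|\ge r+1$. Take a smooth even $J:\R^d\to[0,1]$ with $J=1$ for $|x|\le8dr$ and $J=0$ for $|x|\ge R_0$. Put
\[
F_0(x,\theta)=\chi_0(x)\exp\Big(\beta J(x)\sum_{l=1}^m\cos\theta^l\Big),\qquad A^l_D=\sum_{x_i\in D}e^{i\theta_i^l},
\]
where $\theta^l$ is the $l$-th coordinate of $\theta$. We mostly omit $l$, and abbreviate $A_u=A_{\Delta_u}$ for $u\in\Z^d$.

\begin{prop}\label{base}
There are $\beta$, $z_0$ and an invariant Gibbs measure $\mu_0$ for $(z_0,F_0)$ such that $\Gamma(u):=\E[A_0\bar A_u]\ge0$ and the following holds.
\begin{enumerate}
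\item For large $\ell$ we have $\E|A_{\L_\ell}|^2\ge c\ell^{4-\eta}$ if $d=2$, and $\E\prod_l|\ell^{-d}A^l_{\L_\ell}|^2\ge c$ if $d\ge3$.
\item If $d=2$, there is $\alpha_0>0$ such that for all $u,v\in\Z^2$, $n\ge1$, and all integrable $Y$ depending only on the configuration in $B(v,n)$,
\[
|\E[Y\bar A_u]|\le e^{\alpha_0n}\,\E|Y|\sum_{t\in\Z^2,\ |t|\le n+2R_0}\Gamma(u-v-t).
\]
\end{enumerate}
\end{prop}

\textbf{Proof: }Consider the nearest-neighbour XY model with free boundary conditions on Bernoulli($p$) site percolation on $\Z^d$. Let $g_{\beta,p}(u)$ be its infinite-volume two-point function, averaged over the percolation. We use the following results.
\begin{itemize}
\item For $d\ge3$ there are $\beta$ and $p<1$ with $\inf_ug_{\beta,p}(u)>0$ \cite[Theorem 1.1]{DG}.
\item For every $\beta'$ there are $\beta$ and $p<1$ with $g_{\beta,p}\ge g_{\beta',1}$. This follows from Wells' inequality, see \cite[Section 1.3]{DG}.
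\item For $d=2$ and $\beta'$ large in terms of $\eta$, $g_{\beta',1}(u)\ge c(1+|u|)^{-\eta}$ \cite{FS}.
\end{itemize}
Fix $\beta$ and $p$ accordingly. Take the gas in a large cube with empty boundary condition, and average over the position of the origin in the cube. Local densities are uniformly bounded, so a subsequence converges on all bounded local functions. The limit $\mu_0$ is an invariant Gibbs measure.

\textbf{Part 1: }In finite volume and given the positions, $\theta^1,\dots,\theta^m$ are independent copies of a ferromagnetic XY model. Its correlations $\langle\cos(\theta_i-\theta_j)\rangle$ are non-negative and increase with the couplings \cite{Gi}. In particular $\Gamma\ge0$.

Divide the cube into cells of side $4r$. The weight for inserting a particle near the middle of an empty cell is at least $c(\beta)z_0$. For large $z_0$ the occupied cells therefore dominate Bernoulli($p$) percolation. Keep one particle in each occupied cell, and only the couplings between adjacent cells. This gives $\E|A_{\L_\ell}|^2\ge c\ell^{4-\eta}$ for $d=2$ and $\E|A_{\L_\ell}|^2\ge c\ell^{2d}$ for $d\ge3$. The bound on the product follows by conditional independence and Jensen's inequality.

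\textbf{Part 2: }We combine the embedded Ising model (see \cite{Ch}) with an argument of Newman \cite{Ne}. In finite volume, condition on the positions, on the other coordinates of the marks, and on all $\sin\theta_i$. The signs $\sigma_i$ of $\cos\theta_i$ then form a ferromagnetic Ising model without field.

Let $Y$ be real with $|Y|\le1$, depending only on the particles in a set $I$. Both functions $\sum_{i\in I}\sigma_i\pm Y$ are increasing. By the FKG inequality, the conditional mean of $Y\sigma_j$ is bounded in modulus by that of $\sum_{i\in I}\sigma_i\sigma_j$. Multiply by $|\cos\theta_j|$ and average over the marks:
\[
|\langle Y\cos\theta_j\rangle|\le\sum_{i\in I}\langle\sigma_i\cos\theta_j\rangle=\frac2\pi\sum_{i\in I}\langle\cos(\theta_i-\theta_j)\rangle .
\]
The equality comes from averaging over a global rotation. The same bound holds with $\sin\theta_j$. Passing to $\mu_0$, for complex $Y$ depending on a bounded region $D$ we get
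\begin{equation}\label{sup}
|\E[Y\bar A_u]|\le4\|Y\|_\infty\sum_{t:\ \Delta_t\cap D\ne\emptyset}\Gamma(u-t).
\end{equation}

If $|u-v|\le n+2$, the claim holds because $A_u$ is bounded and $\Gamma(0)>0$. Otherwise fix a configuration $\omega$ in $B(v,n)$. Let $g_\omega$ be the product of the factors $F_0$ between $\omega$ and the particles outside the ball. Let $U$ be the event that the inner boundary layer of width $R_0$ is empty. The DLR equations give
\[
\E[\bar A_u\mid\omega]=\frac{\E[g_\omega1_U\bar A_u]}{\E[g_\omega1_U]} .
\]
Since $d=2$, we have $g_\omega\le e^{Cn}$. The denominator is at least the probability that the inner and outer layers are both empty, hence at least $e^{-Cn}$. Now apply \eqref{sup} to the numerator. \Cox

\subsection{The transfer map}

Extend $k_1,\dots,k_m$ to an infinite sequence which is linearly independent over $\mathbb Q$. By a \emph{random map} we mean an algorithm whose inputs are a configuration and independent auxiliary variables attached to the cubes of a fine grid.

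\begin{prop}\label{transfer}
Let $(z,F)$ be a rotator gas of range $R$, let $\omega$ have the law of an invariant Gibbs measure, and let $\alpha>0$. There is a constant $C_\alpha$ with the following property. For every $\e>0$ there exist a rotator gas $(z',F')$ of range $50R$, a homomorphism
\[
\pi:\R^d\to G,\qquad\pi x=(Kk_1\cdot x,\dots,Kk_N\cdot x,0,0,\dots),\qquad N\ge m,
\]
and a random map $\omega\mapsto\omega'$ such that, for every unit cube $\Delta$:
\begin{enumerate}
\item $|z'-z|\le\e$, and $|F'(x,\theta)-F(x,\pi x)|\le\e$ for all $x,\theta$.
\item With probability at least $1-\e$, the particles $(x,\theta)$ of $\omega$ in $\Delta$ correspond bijectively to the positions $y$ of $\omega'$ in $\Delta$, with $|y-x|\le\e$ and $|e^{i\theta^l}-e^{iKk_l\cdot y}|\le\e$ for $l\le m$.
\item With probability at least $1-C_\alpha e^{-\alpha n}$, the computation of $\omega'$ in $\Delta$ inspects its inputs only within distance $n$ of $\Delta$.
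\item The law of $\omega'$ is an invariant Gibbs measure for $(z',F')$.
\end{enumerate}
\end{prop}

\section{Projection and exact correction}\label{proofs}

This section proves Proposition \ref{transfer}. We first work with finite configurations and construct a random map which takes $\GG_{z,F}$ exactly to $\GG_{z',F'}$.

There are four small parameters $\gamma,\lambda,\rho,\delta$. They are chosen in this order, each small in terms of $\e$, $\alpha$ and the preceding ones. Constants $C$ do not depend on them or on $\pi$. We fix a smooth partition of unity $\varphi_o(y)=\varphi(y-o)$, where $o$ runs through a fine lattice and $\varphi\ge0$ is even and supported in $B(0,\frac13)$.

An \emph{expansion} of a function of $y$ and two labels is a representation
\[
\mathcal K(y;a,a')=\sum_nc_ne^{i\xi_n\cdot y}u_n(a)u_n'(a'),\qquad|y|\le100R,
\]
with $(c_n)$ rapid and $|u_n|,|u_n'|\le1$. Let $[\mathcal K]$ be the infimum of $\sum|c_n|^{1/24}$ over all expansions. It is subadditive and submultiplicative, and $|\mathcal K|\le[\mathcal K]^{24}$. For a smooth function of $y$ alone, Fourier series give $[\mathcal K]\le C\|\mathcal K\|_{C^j}^{1/24}$ with $j=j(d)$.

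If $y$ is replaced by $y+v'(a')-v(a)$ with $|v|,|v'|\le10R$, an expansion turns into one on $|y|\le50R$ with the same coefficients.

\subsection{The projection}

\textbf{Step 1: Marks become positions.} Take $N\ge\max(m,1/\delta)$. By Kronecker's theorem, for large $K$ there is a measurable map $s_*:G\to B(0,\delta)$ such that the first $N$ coordinates of $\theta-\pi s_*(\theta)$ are always within $\delta$ of zero.

Replace each particle $(x,\theta)$ by an \emph{atom} at $y=x+s$ with label $a=(s,q)$. Here $s$ equals $s_*(\theta-\pi x)$ or $-s_*(\pi x-\theta)$ with probability $\frac12$ each, and $q=\theta-\pi y$.

Under $dx\,d\theta$ the variable $\theta-\pi x$ is uniform and independent of $x$. So the atoms form a gas of activity $z$, with a fixed a priori law of labels which is symmetric under $a\mapsto-a$. Their pair factor is
\[
W(y;a,a')=F(y-s'+s,\ \pi y+q'-q).
\]

Let $\zeta$ be a smooth radial cutoff, equal to $1$ for $|y|\le R+1$ and to $0$ for $|y|\ge R+2$. Let $\vartheta:\R\to[0,1]$ be smooth, zero exactly on $(-\infty,1]$, and one on $[2,\infty)$. For $\rho<(\frac12-h)/10$ put
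\[
\chi_\rho(y)=(1-\rho\zeta(y))\,\vartheta\big(\mathrm{dist}(y,O_h^c)/\rho\big),\qquad f(y)=\chi_\rho(y)F(y,\pi y),\qquad E=W-f .
\]
We claim that $\rho$ and then $\delta$ can be chosen so that
\begin{equation}\label{E}
E\ge0,\qquad[\lambda^{-2}E]\le1,\qquad[f]\le C .
\end{equation}

The function $\chi$ vanishes to infinite order on $\partial O_h$. Hence $(1-\chi_\rho)\chi\to0$ in every $C^j$ as $\rho\to0$. Since $[H(y,\pi y)]\le C$, we get $[F(y,\pi y)-f]\to0$ uniformly in $\pi$.

Next insert the series for $F$ into $W-F(y,\pi y)$. The $n$-th term acquires the factor $\overline{u_n(a)}u_n(a')-1$, where $u_n(a)=e^{i(p_n\cdot q-\xi_n\cdot s)}$. For each $n$ we have $\sup|u_n-1|\to0$ as $\delta\to0$. So $[W-F(y,\pi y)]\to0$ by dominated convergence.

It remains to check $E\ge0$. For $y\in O_{h+\rho}$ with $|y|\le R+1$ we have $F(y,\pi y)-f(y)\ge c(\rho)>0$, so small $\delta$ suffices. For all other $y$ either $f=0$ or $W=1\ge f$. This proves \eqref{E}. Note also that $f=E=0$ for $|y|\le1$, while $f=1$ and $E=0$ for $|y|\ge R+2$.

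\medskip
\textbf{Step 2: The error is carried by rare atoms.} Give every atom flags $\iota_o\in\{0,1\}$ for $|o|\le R+3$, a priori independent with mean $\lambda$. Replace $W$ by
\[
\widetilde W=f(y)+\lambda^{-2}E(y;a,a')\sum_o\varphi_o(y)\,\iota_o\iota'_{-o}.
\]
Atoms are more than $1$ apart, so each flag enters the factor of at most one pair. Averaging $\prod\widetilde W$ over the flags therefore gives $\prod W$. We sample the flags from their conditional law, which is a product over finite blocks.

An atom is \emph{active} if one of its flags equals $1$, and \emph{passive} otherwise. A passive atom has the factor $f$ with every other atom, and we forget its label. Let $z'$ be the activity of the passive atoms. The active ones have total activity $z-z'\le C\lambda$.

We need a local way to order the active atoms which respects the reflection $y\mapsto-y$. Choose finitely many smooth even functions $g_i$ with values in $[0,1]$, supported in $B(v_i,\frac13)\cup B(-v_i,\frac13)$ with $1\le|v_i|\le20R$, such that the sets $\{g_i=1\}$ cover $\{1\le|y|\le20R\}$. Give each active atom a \emph{colour} $\sigma=(\sigma_i)_i$ consisting of a priori independent fair signs. Multiply the factor between two active atoms by $\prod_i(1-g_i(y)\sigma_i\sigma_i')$.

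For each $i$ the pairs with $g_i\neq0$ form disjoint paths, since an atom has at most one neighbour near $+v_i$ and one near $-v_i$. Hence the new factors average to $1$. We sample the colours from their conditional law. Active atoms within distance $20R$ now have different colours. Fix a linear order on the colours.

\medskip
\textbf{Step 3: Molecules.} Let $\zeta_j$ be a smooth radial cutoff, equal to $1$ for $|y|\le jR$ and to $0$ for $|y|\ge(j+1)R$. We use a soft version of Mat\'ern's sequential thinning.
\begin{enumerate}
\item[(i)] Go through the active atoms by increasing colour. The atom at $y$ becomes a \emph{centre} with probability $\prod_c(1-\zeta_8(y-c))$, the product running over the centres of smaller colour.
\item[(ii)] Each remaining atom $y$, active or passive, is captured by the centre $c$ with probability $\zeta_3(y-c)$. Centres are more than $8R$ apart, so there is at most one candidate.
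\item[(iii)] Each active atom still left is offered to the centres by increasing colour, and is captured with probability $\zeta_9(y-c)$. The candidates have different colours. One of them is within $9R$, so the atom is captured.
\end{enumerate}
A \emph{molecule} is a centre together with the atoms it has captured. Its label $b$ records their positions $v$ relative to the centre, including $v=0$, and all their labels. We have $|v|\le10R$, and there are at most $C$ atoms. The atoms outside molecules are passive; we call them \emph{survivors}.

The probability in (i) of not becoming a centre equals
\[
\sum_{\upsilon\in\{0,1\}}(-1)^\upsilon\prod_c\big(1-\upsilon\,\zeta_8(y-c)\big).
\]
In order to compute densities we add these variables $\upsilon$ to the labels. Then every factor in the weight of an outcome involves at most two of the survivors and molecules. For each captured atom $y$ and each centre $c$ of another molecule we include the factor $1-\zeta_3(y-c)$. It is present for captures in (iii) and equals $1$ for captures in (ii).

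Thus the outcome is described by a gas with two kinds of objects. Survivors have activity $z'$ and pair factor $f$. Molecules have a signed intensity $dc\,\nu_0(db)$, which contains their internal factors. Its total variation is at most $C\lambda$, because the centre is active. A molecule and a survivor at relative position $x$ have the factor
\[
P(x;b)=(1-\zeta_3(x))\prod_{v\in b}f(x-v),
\]
and two molecules have a factor $Q(y;b,b')$.

Both $P$ and $Q$ are products of at most $C$ factors of the kinds above. By \eqref{E} they have expansions on $|y|\le50R$ with $\sum|c_n|^{1/24}\le C$. Put $T(b)=B(0,4R)\cup\bigcup_{v\in b}B(v,R+2)$. Then
\begin{equation}\label{supp}
\begin{aligned}
&P(x;b)=0\text{ for }|x|\le3R,&&P(x;b)=1\text{ for }x\notin T(b),\\
&Q(y;b,b')=0\text{ for }\mathrm{dist}(y,T(b))\le R,\quad&&Q(y;b,b')=1\text{ for }|y|\ge41R .
\end{aligned}
\end{equation}
The zeros of $Q$ come from the factors $1-\zeta_8$ and $1-\zeta_3$.

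The whole system is invariant under the reflection $y\mapsto-y$, $a\mapsto-a$, $\iota_o\mapsto\iota_{-o}$. We write $\bar b$ for the reflected label.

\medskip
\textbf{Step 4: Anchors.} Replace each molecule by an anchor $M$, with $M_1$ at the centre and a fair sign $\vs_M$. The shape of the anchor is drawn with density $I^{-1}\prod_{j<k}f(M_k-M_j)$. The normalization satisfies $I\ge1/C$, since $f\ge1/C$ on the balls $B(w_k-w_j,\frac14)$. Let $X$ consist of the survivors and the new anchors.

We record the label in the frame of the anchor: $b_M=b$ if $\vs_M=+$, and $b_M=\bar b$ otherwise. The factor between two molecules becomes
\[
Q_{M,M'}=Q\big(\vs_M(M_1'-M_1);b_M,b_{M'}\big),
\]
with $b_{M'}$ reflected if the two signs differ. It is symmetric in $M$ and $M'$.

By \eqref{supp}, whenever the weight is non-zero, $f=1$ between a new anchor and all other particles, and $P=1$ between a molecule and the particles of the other new anchors. So the image of $\GG_{z,F}$ is $\mathcal N(X)\,\GG_{z',f}(dX)$, where
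\begin{equation}\label{N}
\mathcal N(X)=\sum_{\MM}\int\prod_{M\in\MM}\nu(db_M)\prod_{\{M,M'\}\subset\MM}Q_{M,M'}\prod_{M\in\MM}\ \prod_{x\in X\setminus M}P\big(\vs_M(x-M_1);b_M\big).
\end{equation}
Here $\MM$ runs over all sets of anchors of $X$, and $\nu=\nu_0/(2Iz'^6)$ has total variation $\|\nu\|\le C\lambda$.

\subsection{Representation by new rotators}

\begin{lem}\label{rep}
There is a real regular function $H_*$ with $H_*(-x,-\theta)=H_*(x,\theta)$ and $H_*=1$ for $|x|\ge50R$, such that for every finite admissible $X$
\[
\int\prod_{i<j}H_*(x_j-x_i,\theta_j-\theta_i)\prod_id\theta_i=\mathcal N(X).
\]
Moreover $\|H_*-1\|_\infty$ is arbitrarily small if first $\gamma$ and then $\lambda$ are small.
\end{lem}

\textbf{Proof: }We define factors for ordered pairs of particles. The function $H_*$ is the product of all of them over both orders of a pair.

\textbf{Step a: Separation of variables.} Put $t_M=\vs_M(M_2-M_1)$. Multiply the expansions of $P-1$ and $Q-1$ by the partition of unity and take real parts. For $x\in X\setminus M$ and distinct anchors $M,M'$ we obtain
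\begin{align*}
P(\vs_M(x-M_1);b)-1&=\sum_{n\in\PP}c_n\,\phi_n(\vs_M(x-M_1))\,u_n(b),\\
Q_{M,M'}-1&=\sum_{n\in\QQ:\ \tau_n=\vs_M\vs_{M'}}c_n\,\phi_n(\vs_M(M_2'-M_1))\,u_n(b_M)\,u_n'(b_{M'})\,g_n(t_{M'}).
\end{align*}
The second line uses $\vs_M(M_1'-M_1)=\vs_M(M_2'-M_1)-\vs_M\vs_{M'}t_{M'}$.

Here $\PP$ and $\QQ$ are disjoint countable sets and $\tau_n=\pm1$. The $c_n>0$ are rapid, with $\sum c_n^{1/24}\le C$. The functions $u_n,u_n'$ are real and bounded by $1$. Each $g_n$ is a sine or cosine wave. Each $\phi_n$ is such a wave times $\varphi_{o_n}$, where $r-1\le|o_n|\le43R$. By \eqref{supp} we may assume
\begin{equation}\label{vanish}
u_n(b)=0\quad\text{if }n\in\PP\text{ and }\mathrm{dist}(o_n,T(b))>1 .
\end{equation}

\textbf{Step b: Cables.} Every index $n$ receives its own coordinates of $G$. We suppress $n$ in the following notation.
\begin{itemize}
\item For $n\in\PP$ let $p_1,p_2,p_3$ be three new coordinate vectors and $p_4=-p_1-p_2-p_3$. Put $a_k=o_n+w_1-w_k$ for $k\le4$.
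\item For $n\in\QQ$ let $p_1,p_2$ be two new coordinate vectors and $p_3=-p_1-p_2$. Put $a_k=o_n+\tau_n(w_{2k}-w_2)-(w_{2k-1}-w_1)$ for $k\le3$.
\end{itemize}
Let $\Theta$ be a smooth cutoff, equal to $1$ on $B(0,3)$ and supported in $B(0,4)$. Put $\phi_{n,1}=\phi_n$, and $\phi_{n,k}=\Theta(\cdot-a_k)$ for $k\ge2$. The \emph{cable} $n$ is the pair factor
\[
\prod_k\big(1+2\gamma c_n^{1/8}\phi_{n,k}(x)\cos(p_k\cdot\theta)\big).
\]
The product of all cables is $1+O(\gamma)$.

\textbf{Step c: Sockets.} An anchor $M$ has one \emph{socket} for each $n\in\PP$ and two for each $n\in\QQ$. A socket $i$ has a phase $\beta_i$, a weight $D_i$ and a target:
\[
\begin{array}{l|lll}
&\text{phase}&\text{weight}&\text{target}\\\hline
n\in\PP&\sum_{k\le4}p_k\cdot\theta_{M_k}&\gamma^{-4}c_n^{1/2}u_n(b)&o_n\\
n\in\QQ,\text{ odd}&\sum_{k\le3}p_k\cdot\theta_{M_{2k-1}}&\gamma^{-3/2}c_n^{5/16}u_n(b)&\hat o_n\\
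n\in\QQ,\text{ even}&\sum_{k\le3}p_k\cdot\theta_{M_{2k}}&\gamma^{-3/2}c_n^{5/16}u_n'(b)g_n(t_M)&-\tau_n\hat o_n
\end{array}
\]
where $\hat o_n=o_n-\tau_n(w_2-w_1)$.

A finite set $S$ of sockets is \emph{compatible} if the targets of its $\PP$-sockets are more than $10$ apart, and likewise those of its $\QQ$-sockets. The empty set is compatible. We want every anchor to contribute
\[
\Psi(M)=1+\sum_{S\text{ compatible}}\int\nu(db)\prod_{i\in S}D_i\cos\beta_i .
\]

The phases depend only on differences of marks. Expanding the products of cosines, and reading vertex numbers modulo $6$, we get
\[
\Psi(M)=1+\sum_je_j\,\tilde g_j(t_M)\cos\Big(\sum_{k=1}^6q_{j,k}\cdot(\theta_{M_{k+1}}-\theta_{M_k})\Big).
\]
Here $e_j>0$, and $\pm\tilde g_j$ is a product of waves. The coefficients satisfy
\[
\sum_je_j^{1/6}\le\|\nu\|^{1/6}\prod_i\big(1+2\|D_i\|_\infty^{1/6}\big)\le C(\gamma)\lambda^{1/6}.
\]
Take a further new coordinate vector $q_j$ for each $j$. For $k=1,\dots,6$ introduce the pair factor
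\[
1+2\Theta(x-w_{k+1}+w_k)\sum_j(e_j/2)^{1/6}\,\tilde g_{j,k}(x)\cos\big((q_j+q_{j,k})\cdot\theta\big),
\]
where $\tilde g_{j,1}=\tilde g_j$ and $\tilde g_{j,k}=1$ for $k\ge2$.

By Lemma \ref{geo}, the pairs on which these factors act form a hexagon in each anchor and disjoint paths in every other cluster. Integrate over the coordinates $q_j$. A path gives $1$. On a hexagon a non-constant term survives only if all six edges select the same $j$ and the same sign of the exponential. This gives exactly $\Psi(M)$.

The definition of $H_*$ is now complete, and its symmetry, range and smallness follow. It is regular because $\sum_i\|D_i\|_\infty^a<\infty$ for every $a>0$, and each factor is built from waves and translates of two fixed smooth functions.

\textbf{Step d: Integrating one cable.} Fix $n$. Multiply its factors, over all ordered pairs in $X$, by $\cos\beta_i$ for a chosen family of its sockets. We claim that the integral over the coordinates of this cable is as follows.
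\begin{enumerate}
\item[(Q)] For $n\in\QQ$ it is the sum, over the bijections $M\mapsto M'$ from the anchors with a chosen odd socket to those with a chosen even socket, of
\[
\prod_M\tfrac12\gamma^3c_n^{3/8}\,\phi_n(\vs_M(M_2'-M_1))\,1_{\vs_M\vs_{M'}=\tau_n}.
\]
\item[(P)] For $n\in\PP$ call $M,M'$ \emph{opposed} if $\vs_M=+$, $\vs_{M'}=-$ and $|M_1'-M_1-o_n|\le r/2$. If no two chosen anchors are opposed, the integral is
\[
\prod_{M\text{ chosen}}\ \sum_{x\in X\setminus M}\gamma^4c_n^{1/2}\,\phi_n(\vs_M(x-M_1)).
\]
\end{enumerate}

Call an ordered pair of particles with difference in $B(a_k,4)$ a \emph{$k$-arc}. Expand all cosines into exponentials. A term assigns an integer flow to every arc and a charge $\pm1$ to every chosen socket.

Let $\kappa_k(x)$ be the flow on the $k$-arc leaving $x$, or zero if there is none. The \emph{outflow} at $x$ is $\sum_k\kappa_k(x)p_k$, and the inflow is defined likewise. The \emph{pattern} of a socket places $p_k$ at its $k$-th vertex and zero elsewhere. It makes sense for every cluster containing those vertices. A term survives exactly when, in every cluster, outflow minus inflow is the combination of patterns given by the charges.

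All arcs leaving a cluster end in a single cluster, and all arcs entering it come from a single cluster. Arcs advance in the direction of $o_n$. So the clusters form finite chains. We show that if the outflow of a cluster $C$ is an integer combination of patterns, then so is the inflow of the next cluster. By induction along the chain, this then holds for all outflows and inflows. The tool is Lemma \ref{geo}(1), applied to the heads of arcs with non-zero flow.

\emph{The case $n\in\QQ$.} For $j\ne k$ the vector $a_k-a_j$ involves four different $w$'s, so at most one arc leaves each particle. Any two of the $p_k$ are independent. Thus the flow out of $C$ has a common value on the $k$-arcs from $C_{2k-1}$, a common value on the $k$-arcs from $C_{2k}$, and is zero elsewhere.

In the first family the heads lie, up to a common translation, near $(\vs_C-1)w_{2k-1}+\tau_nw_{2k}$. This forces $\vs_C=+$, and the heads are the even vertices of a cluster of sign $\tau_n$. In the second family they lie near $(\vs_C+\tau_n)w_{2k}-w_{2k-1}$. This forces $\vs_C=-\tau_n$, and the heads are the odd vertices of a cluster of sign $-$. This proves the induction step.

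These signs also show that no triple of vertices both receives and emits flow. Hence a surviving term joins the chosen sockets in odd--even pairs with $\vs_M\vs_{M'}=\tau_n$, by three arcs each, and has no other flow. Conversely, for such a pair with $\phi_n\ne0$, all three arcs exist and $\Theta=1$ on the second and third. Two choices of sign, and a factor $\frac12$ from each socket, give (Q).

\emph{The case $n\in\PP$.} Let the outflow of $C$ be $\mathfrak m$ times the pattern. Since $\sum_kp_k=0$ is the only relation among the $p_k$, there are integers $\mathfrak n(x)$ with
\[
\kappa_k(x)=\mathfrak n(x)+\mathfrak m\,1_{x=C_k}.
\]

Suppose that $\mathfrak m\ne0$ and $\vs_C=-$. Up to a common translation, the $k$-arc from $C_j$ ends near $-w_j-w_k$. So $\kappa_j(C_j)\ne0$ for at most one $j\le4$. For the other three, $\kappa_k(C_j)=-\mathfrak m$ for all $k\ne j$. This produces heads near $-w_1-w_2$ and near $-w_3-w_4$, which is impossible. Therefore $\mathfrak m\ne0$ implies $\vs_C=+$.

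Next suppose that $\mathfrak n\neq0$ at two particles $x,x'$, with $x-x'$ near $w_i-w_j$. Each emits flow on at least three arcs. Choose such arcs of type $k\ne i$ from $x$ and of type $k'\notin\{j,k\}$ from $x'$. Their heads differ by about $w_i-w_j-w_k+w_{k'}$, where nothing cancels. This is impossible too. So $\mathfrak n$ is non-zero at no more than one particle $x$.

The flow out of $C$ is therefore a sum of two stars. The first has strength $\mathfrak m$ and leads from $C_1,\dots,C_4$ to a common head. The second has strength $\mathfrak n(x)$ and leads from $x$ to the vertices $1,\dots,4$ of a cluster of sign $-$. If $x=C_j$ and the stars cancel on the $j$-arc, the common head of the first star supplies vertex $j$. The inflow of the next cluster is $\mathfrak n(x)$ times the pattern, which proves the induction step.

Non-zero outflows occur only for sign $+$ and non-zero inflows only for sign $-$, so they never cancel within a cluster. Hence each star belongs to a chosen anchor, and each chosen anchor has a star. If both stars were present between two clusters, these would be opposed. So the stars are disjoint. Conversely, if $\phi_n(\vs_M(x-M_1))\ne0$, the four arcs between $M$ and $x$ exist and $\Theta=1$ on the last three. Two signs and a factor $\frac12$ give (P).

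\textbf{Step e: Summation.} All series below converge absolutely. Expand $\prod_M\Psi(M)$. This selects a set $\MM$ of anchors, labels $b_M$, and compatible sets $S_M$.

First sum over the $\QQ$-sockets, using (Q). If a socket of $M$ is paired with $M'$, its target is within $2$ of $\vs_M(M_1'-M_1)$. So compatibility says precisely that each unordered pair of anchors is joined at most once. The sum is
\[
\prod_{\{M,M'\}\subset\MM}\Big(1+\tfrac12(Q_{M,M'}-1)+\tfrac12(Q_{M',M}-1)\Big)=\prod_{\{M,M'\}\subset\MM}Q_{M,M'} .
\]

Now consider the $\PP$-sockets. If two anchors chosen for the same $n$ are opposed, the term vanishes: by \eqref{vanish} and \eqref{supp}, either $u_n(b_M)=0$ or $Q_{M,M'}=0$. We may therefore use (P) in every term. Compatibility now says that $M$ is joined to each particle at most once. The sum is the last product in \eqref{N}. \Cox

\subsection{Locality and the Gibbs property}

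\textbf{Proof of Proposition \ref{transfer}: }Put $F'=fH_*$. Then $(z',F')$ is a rotator gas of range $50R$, with smooth part $\chi\chi_\rho$, and part 1 holds.

We complete the random map by sampling new marks on $X$ with density proportional to $\prod H_*$. By \eqref{N} and Lemma \ref{rep}, the map takes $\GG_{z,F}$ to $\GG_{z',F'}$.

\textbf{Parts 2 and 3: }Apply the same steps to the infinite configuration $\omega$. Step 1 acts on single particles, and the flags are sampled in independent finite blocks. So the flagged atoms form a Gibbs process with the bounded pair factor $\widetilde W$. The $j$-th correlation function of the active atoms is thus at most $(C\lambda)^j$.

With probability at least $1-C(\lambda+\delta)$, no active atom is within $11R$ of $\Delta$ and no particle is within $\delta$ of $\partial\Delta$. This gives part 2.

Link two active atoms if they are within $21R$. Colours, molecules and anchors are constructed separately for each connected component. A chain of $j$ linked atoms starts near a given cube with probability at most $(C\lambda)^j$.

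The new marks are sampled by coupling from the past, as in \cite{HS}. Put $\e_*=\|H_*-1\|_\infty$. The conditional density of one mark given the others is at least $1-C\e_*$. A heat-bath update can therefore ignore its at most $C$ neighbours with probability $1-C\e_*$. The backward exploration reaches generation $j$ with probability at most $(C\e_*)^j$, and each generation moves by at most $50R$. Taking $\e_*$ and $\lambda$ small proves part 3.

\textbf{Part 4: }The transformation $(x,\theta)\mapsto(x+t,\theta+\pi t)$ preserves the law of $\omega$ and translates the atoms by $t$. All later steps are covariant in law, and the law of the new marks is invariant under adding a constant. So the law $\mu'$ of $\omega'$ is invariant.

For the DLR equations we use the entropy argument behind the variational principle, compare \cite[Section 15.4]{Ge} and \cite[Section 3]{JK}. Let $Z(L)$ and $Z'(L)$ be the partition functions of the two gases in a cube of side $L$. The restriction of $\omega$ to $\L_L$ has law at most $e^{CL^{d-1}}\GG_{z,F}/Z(L)$. Let $P_L$ be the law of its image, which lies in the concentric cube of side $L+2R$.

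Every input particle is within $11R$ of an output particle, so
\[
Z'(L+2R)\le Z(L+24R)\le e^{CL^{d-1}}Z(L).
\]
Hence $P_L\le e^{CL^{d-1}}\mu_L'$, where $\mu_L'$ is the Gibbs distribution of $(z',F')$ in the cube of side $L+2R$.

Fix a cube $D$ and a large integer $n$. Consider the translates of $D$ by $n\Z^d$ which lie in $\L_L$. Given the rest of the configuration, they are independent under $\mu_L'$, with laws given by the specification. By the chain rule and superadditivity of relative entropy, the conditional relative entropies of $P_L$ in these cubes sum to at most $CL^{d-1}$. Their average therefore tends to zero as $L\to\infty$. By Pinsker's inequality, so does the average total variation distance.

By part 3, $P_L$ and $\mu'$ agree asymptotically around all but a vanishing fraction of the cubes. Thus under $\mu'$, the conditional law in $D$, given the configuration outside $D$ and within distance $n/2$ of it, is given by the specification. Let $n\to\infty$. \Cox

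\section{The limiting potential and its structure factor}\label{limit}

Start from $\omega^0$ with law $\mu_0$, and apply Proposition \ref{transfer} repeatedly with accuracies $\e_0,\e_1,\dots$. We obtain gases $(z_j,F_j)$ of range $R_j=50^jR_0$, homomorphisms $\pi_j$, and configurations $\omega^j$ with sets of positions $X^j$. Let $K$ be the frequency used in $\pi_0$. Fix $l$, put $k=Kk_l$, and define
\[
B^0_D=A_D,\qquad B^j_D=\sum_{y\in X^j\cap D}e^{ik\cdot y}\quad(j\ge1).
\]
Each $\e_j$ will be subject to finitely many smallness conditions, which depend only on earlier choices.

We first fix the rates. Put $\alpha_j=\alpha_0+1+2^{-j}$ for $j\ge1$, with $\alpha_0=1$ if $d\ge3$. We can arrange that
\begin{equation}\label{loc}
\mathbb P\big(\text{computing $\omega^j$ in $\Delta$ from $\omega^0$ needs inputs beyond distance $n$}\big)\le C_je^{-\alpha_jn},
\end{equation}
where $C_j$ does not depend on $\e_{j-1}$. For $j=1$ this is part 3 of the proposition. For $0<\sigma<1$, the probability at stage $j+1$ is at most
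\[
C_\alpha e^{-\alpha\sigma n}+Cn^dC_je^{-\alpha_j(1-\sigma)n}.
\]
Choose $\sigma$ small and then $\alpha$ large.

\begin{lem}\label{conv}
If the $\e_j$ decrease fast enough, then $z_j\to z>0$, and $F_j$ converges uniformly to a continuous even function $f_\infty(x)$. The potential $V(x)=-\log f_\infty(x/K)$ is $\psi$-short-ranged. The sets $X^j$ converge locally almost surely to a translation-invariant Gibbs process $X$ for $-\log f_\infty$ at activity $z$.
\end{lem}

\textbf{Proof: }By part 1 of Proposition \ref{transfer},
\[
|F_{j+2}(x,\theta)-F_{j+1}(x,\theta')|\le\e_{j+1}+2\e_j\qquad\text{for all }\theta,\theta'.
\]
So the limit exists and does not depend on $\theta$. It vanishes outside $O_0$. Taking $\sum_j\e_j<z_0$ gives $z>0$.

For $|x|\ge R_j$, all $F_i$ are within $\sum_{i\ge j}\e_i$ of $1$. For $j\ge1$ we make this sum smaller than $\frac12\min(\psi(KR_{j+1}),e^{-R_{j+1}})$. This gives the decay of $V$.

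The convergence of $X^j$ follows from part 2 and the Borel--Cantelli lemma. The insertion weights converge uniformly on admissible configurations to the continuous function $\prod_yf_\infty(y-x)$. Hence \eqref{GNZ} passes to the limit for continuous local test functions of the positions. \Cox

\medskip
Write $B_D=\sum_{y\in X\cap D}e^{ik\cdot y}$. For cubes $D$ it is the limit of $B_D^j$ in $L^1$. From now on $\ell$ is an integer and $\L=\L_\ell$.

\begin{prop}\label{lower}
Let $d=2$. If the $\e_j$ decrease fast enough, then $\E|B_\L|^2\ge\frac14\E|A_\L|^2$ for all $\ell$.
\end{prop}

\textbf{Proof: }Fix $j$ and $v\in\Z^2$, and put $Y=B^{j+1}_{\Delta_v}-B^j_{\Delta_v}$. This variable is bounded. By part 2 of Proposition \ref{transfer} we have $\E|Y|\le C_j'\e_j$, with $C_j'$ independent of $\e_j$ and $v$.

Let $Y_n$ be the conditional expectation of $Y$ given $\omega^0$ in $B(v,n)$, and let $Y_0=0$. By \eqref{loc}, after enlarging $C_j'$,
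\[
\E|Y_n-Y_{n-1}|\le C_j'\min\big(\e_j,e^{-(\alpha_0+1)n}\big).
\]
Apply Proposition \ref{base}(2) to each difference, and sum over $u,v\in\L\cap\Z^2$. For every $t$ the Cauchy--Schwarz inequality gives
\[
\sum_{u,v}\Gamma(u-v-t)=\E[A_{\L+t}\bar A_\L]\le\E|A_\L|^2 .
\]
Consequently
\[
\big|\E[(B^{j+1}_\L-B^j_\L)\bar A_\L]\big|\le CC_j'\sum_{n\ge1}n^2e^{\alpha_0n}\min\big(\e_j,e^{-(\alpha_0+1)n}\big)\ \E|A_\L|^2 .
\]
The prefactor does not depend on $\ell$, and it is at most $2^{-j-2}$ for small $\e_j$. Summing over $j$ gives $|\E[B_\L\bar A_\L]|\ge\frac12\E|A_\L|^2$. Apply the Cauchy--Schwarz inequality once more. \Cox

\medskip
For the upper bound we apply an inequality of Mermin's type \cite{Me} on each of a geometric sequence of scales. The corresponding bound for lattice rotators is due to McBryan and Spencer \cite{MS}.

\begin{prop}\label{upper}
Let $d=2$. There is $\eta'\in(0,1)$ such that $\E|B_\L|^2\le C\ell^{4-\eta'}$.
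\end{prop}

\textbf{Proof: }Constants may now depend on the whole construction.

\textbf{Step 1: Reduction to the first layer.} Let $T_t$ act on first-layer configurations by $(x,\theta)\mapsto(x+t,\theta+\pi_0t)$. It preserves $\mu_0$ and its specification. Replacing $\omega^0$ by $T_t\omega^0$ translates the conditional law of $X$ by $t$. With $b=\E[B_{\Delta_0}\mid\omega^0]$ we therefore have
\[
\E[B_\L\mid\omega^0]=\int_\L e^{ik\cdot t}\,b\circ T_{-t}\,dt+O(\ell).
\]
By \eqref{loc}, the mean conditional variance of $B_\L$ is $O(\ell^2)$. Also by \eqref{loc}, $b$ is within $Ce^{-L_0}$ in $L^1$ of a bounded function $b_0$ of the configuration in $B(0,L_0)$. We take $L_0=\ell^{1/4}$.

\textbf{Step 2: Contraction on one scale.} Put $L_j=5^jL_0$. Let $\phi_j$ be a smooth probability density on $B(0,L_j)$ with $\|\nabla\phi_j\|_1\le C/L_j$. Define
\[
g_j=\int\phi_j(t)e^{ik\cdot t}\,b_j\circ T_{-t}\,dt,\qquad b_{j+1}=\langle g_j\rangle,
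\]
where $\langle\cdot\rangle$ is the specification kernel in $B(0,4L_j)$. For large $\ell$, inductively, $b_j$ depends only on $B(0,L_j)$ and $g_j$ only on $B(0,2L_j)$. We claim that
\begin{equation}\label{contr}
\|b_{j+1}\|_\infty\le(1-c)\|b_j\|_\infty .
\end{equation}

Write $L=L_j$ and $e=k/|k|^2$. Let $\mathcal D$ be the derivative along the flow which moves each particle by the generator of $T_{se}$, multiplied by a cutoff $\zeta(x/L)$. Here $\zeta$ is smooth, equal to $1$ on $B(0,3)$, and compactly supported in $B(0,4)$. Then
\[
\mathcal Dg_j=ig_j+O(\|b_j\|_\infty/L).
\]

Let $\varrho$ be the density of $\langle\cdot\rangle$, which is smooth for each particle number. Let $\mathcal S$ be $\mathcal D\log\varrho$ plus the divergence of the flow. All derivatives of $\varrho$ vanish where $\varrho$ does. Integration by parts gives
\[
\langle\mathcal S\rangle=0,\qquad\langle\mathcal Dg_j\rangle=-\langle g_j\mathcal S\rangle,\qquad\langle\mathcal S^2\rangle=-\langle\mathcal D\mathcal S\rangle .
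\]

For two particles within distance $R_0$, the differences of positions and marks have first derivatives $O(L^{-1})$ and second derivatives $O(L^{-2})$ along the flow. Since $F_0\ge0$ is smooth, $|\nabla F_0|^2\le CF_0$. So such a pair contributes at most $C/(L^2F_0)$ to $|\mathcal D\mathcal S|$. The divergence contributes at most $C/L^2$ per particle.

By \eqref{GNZ}, the factor $1/F_0$ cancels against the insertion weight. Therefore $\langle\mathcal S^2\rangle\le C$, uniformly in $L$ and in the boundary condition. It follows that
\[
|\langle g_j\rangle|\le C\big(\|b_j\|_\infty^2-|\langle g_j\rangle|^2\big)^{1/2}+C\|b_j\|_\infty/L,
\]
which implies \eqref{contr} for large $\ell$.

\textbf{Step 3: Iteration.} Put
\[
\tilde b_j=\int(\phi_0*\dots*\phi_{j-1})(t)\,e^{ik\cdot t}\,b_0\circ T_{-t}\,dt .
\]
This function depends only on $B(0,L_j)$. By induction, the DLR equations give $\E[Y\tilde b_j]=\E[Yb_j]$ for every bounded $Y$ depending only on the outside of that ball. By \eqref{contr}, the correlation of $\tilde b_j\circ T_{-t}$ and $\tilde b_j\circ T_{-t'}$ is at most $C(1-c)^j$ in modulus whenever $|t-t'|>2L_j$.

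Replacing $b_0$ by $\tilde b_j$ changes the integral over $\L$ by $O(\ell L_j)$. Choose $j$ with $L_j$ of order $\ell^{1/2}$. Then
\[
\E|B_\L|^2\le C\ell^4\big((1-c)^j+\ell^{-1/2}\big),
\]
and $j$ is of order $\log\ell$. \Cox

\bigskip
\textbf{Proof of Theorem \ref{main}: }By Lemma \ref{conv}, the process $KX$ is a translation-invariant Gibbs measure for the $\psi$-short-ranged potential $V$ at activity $K^{-d}z$. Under this dilation the wave vector $Kk_l$ becomes $k_l$.

We impose the smallness conditions for all $l\le m$. Propositions \ref{base}(1) and \ref{lower} give the lower bound, and Proposition \ref{upper} gives the upper bound, for side lengths in $K\mathbb N$. Rounding the side length changes the sum over particles by $O(\ell)$, which does not affect either bound. \Cox

\bigskip
\textbf{Proof of Theorem \ref{quasi}: }The variables $\ell^{-d}A_\L^l$ and $\ell^{-d}B_\L^l$ are uniformly bounded. By part 2 of Proposition \ref{transfer}, their distance in $L^1$ can be made arbitrarily small, uniformly in $\ell$. Proposition \ref{base}(1) then gives $\E\prod_l|\ell^{-d}B^l_\L|^2\ge c/2$ for large $\ell$.

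By the mean ergodic theorem each $\ell^{-d}B^l_\L$ converges in $L^2$, and the modulus of the limit is translation invariant. Hence all $m$ limits are non-zero for a set of ergodic components of positive measure. Almost all ergodic components are Gibbs measures. Choose one which lies in this set, and dilate by $K$. \Cox

\end{document}
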